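\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,enumitem}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\orb}{\mathfrak{O}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Car}{\mathsf{C}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
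\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}

\title{Frobenius splitting of conjugacy classes in good characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a connected reductive group $G$ in good characteristic $p>0$, with $[G,G]$ simply connected.
We prove that the normalization of the closure of every conjugacy class of $G$, and of every adjoint orbit, is strongly $F$-regular and Gorenstein and has a rational resolution.
This extends the theorem of Hinich and Panyushev to all good primes.
We deduce that dominant line bundles on $T^*(G/P)$ have no higher cohomology for any parabolic subgroup $P$, and that the ring of functions on a nilpotent orbit has a good filtration and the same character as in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction} \label{s_intro}
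Let $G$ be a connected reductive group over an algebraically closed field $k$, with Lie algebra $\g$.
The closure of a nilpotent orbit $\orb \subset \g$ need not be normal, and its normalization is $\Spec k[\orb]$.
For $k=\C$, Hinich \cite{Hinich} and Panyushev \cite{Panyushev} proved that this variety is Gorenstein with rational singularities.
A companion statement concerns a parabolic subgroup $P \leq G$ and the line bundle $\LL$ on $G/P$ attached to a dominant weight: one has
\begin{equation} \label{eq_van}
H^i(T^*(G/P), \LL) = 0 \quad \mbox{for all } i>0,
\end{equation}
see \cite{Broer}.
These facts are basic tools for describing $\C[\orb]$ as a $G$-module and for deciding which orbit closures are normal.
Both rest on the Grauert--Riemenschneider theorem, which fails in characteristic $p>0$.

It is a long-standing problem whether they remain true when $p$ is good for $G$, and whether $\Spec k[\orb]$ is then Frobenius split; for background we refer to \cite[Chapter 5]{BK} and \cite[\S 8]{JaNil}, and for \eqref{eq_van} to \cite{Tange}.
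Reduction modulo $p$, together with \cite{Hara, MS}, gives a positive answer for $p$ beyond an unspecified bound depending on the root system.
For $\GL_n$, Donkin \cite{Donkin} proved that orbit closures are normal and that their coordinate rings have good filtrations, and Mehta and van der Kallen \cite{MvdK} proved that they are Frobenius split with rational singularities.
For arbitrary $G$ and good $p$, Kumar, Lauritzen and Thomsen \cite{KLT} split $T^*(G/P)$ by means of the Steinberg module.
They obtained \eqref{eq_van} when $P$ is a Borel subgroup or $\LL$ is ample, and they treated the subregular orbit.
Thomsen \cite{Thomsen} dealt with further Richardson orbits, Xiao and Shu \cite{XS} proved normality of many orthogonal and symplectic orbit closures, and Tange \cite{Tange} established \eqref{eq_van} for $\GL_n$.
To our knowledge, the general case of \eqref{eq_van} was open even for trivial $\LL$, and so was the Cohen--Macaulay property of $k[\orb]$.

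In this paper we settle these questions for every good prime.
If $[G,G]$ is simply connected and $\orb$ is any conjugacy class or adjoint orbit, then the normalization of $\overline{\orb}$ is strongly $F$-regular, hence Frobenius split; it is Gorenstein and it has a rational resolution (Theorem \ref{th_main}).
The vanishing \eqref{eq_van} holds for all $P$ and all dominant $\LL$ (Theorem \ref{th_cotangent}).
For nilpotent $\orb$, the ring $k[\orb]$ has a good filtration and its graded character does not depend on $p$ (Theorem \ref{th_good}).
The proofs involve no case analysis of orbits.

Our starting point is the method by which Ambrosio \cite{Ambrosio}, extending \cite{ACE}, studies closures of Jordan classes in positive characteristic.
An \'etale slice replaces $G$ by the centralizer of a semisimple element, and a log-like map in the sense of Bardsley and Richardson \cite{BR} then trades unipotent elements for nilpotent ones.
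We use the second step to bring together structures that exist on only one of its two sides.
The Lie algebra provides a grading and contracting transversal slices.
These show that the Cartier operator is nilpotent on the higher cohomology of the canonical bundle of a resolution of $\overline{\orb}$, which is a weak substitute for the Grauert--Riemenschneider theorem.
The group provides a candidate splitting, given by a matrix coefficient of the Steinberg module.
A trace formula then expresses the obstruction to its being a splitting as a sum over the $\F_q$-points of the resolution.
This sum equals $1$, because the Steinberg character of a finite group of Lie type vanishes on nontrivial unipotent elements (Theorem \ref{th_split}).

The idea of transporting Steinberg matrix coefficients to the nilpotent cone comes from \cite{KLT}; what is new is the way of evaluating them on an arbitrary orbit.
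Point counts were related to splittings of affine space by Knutson \cite{Knutson}, and working up to nilpotence of the Cartier operator is the point of view of Blickle and B\"ockle \cite{BlBo}.

\subsection{Structure of the paper}
Section \ref{s_notation} collects the results we quote and three general lemmas.
Section \ref{s_slices} contains the part of the argument that takes place in the Lie algebra.
In section \ref{s_split} we construct the splitting and prove the main results for nilpotent orbits and their covers.
Arbitrary classes are treated in section \ref{s_reduction}.
Section \ref{s_appl} is devoted to applications and to an example.

\section{Notation and recollections} \label{s_notation}
From now on $k$ has characteristic $p>0$, and $q$ stands for $p^n$ with $n \geq 1$.

\subsection{Notions from algebraic geometry} \label{ss_ag}
Let $X$ be a smooth equidimensional variety.
The \emph{Cartier operator} $\Car \colon \omega_X \to \omega_X$ is the trace of the Frobenius morphism $F$, see \cite[\S 1.3]{BK}.
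It is additive, it satisfies $\Car(f^p \eta) = f \Car(\eta)$ and it commutes with \'etale pull-back.
In \'etale coordinates $t_1, \dots, t_m$ and for $a \in \Z_{>0}^m$, it sends $t^a \frac{dt}{t}$ to $t^{a/p} \frac{dt}{t}$ if $a \in p\Z^m$ and to zero otherwise.
It acts on all the groups $H^i(X, \omega_X)$.
If $\theta$ is a nowhere vanishing section of $\omega_X$ and $\Car(f\theta) = \theta$, then $b \mapsto \Car(bf\theta)/\theta$ is a Frobenius splitting of $X$.

A finitely generated domain $R$ is \emph{strongly $F$-regular} if for every nonzero $h \in R$ there are $n$ and an additive map $\varphi \colon R \to R$ with $\varphi(a^q b) = a \varphi(b)$ and $\varphi(h) = 1$.
It suffices to check this for a single $h$ such that $R[1/h]$ is regular.
Strongly $F$-regular rings are normal and Cohen--Macaulay, and the property descends along faithfully flat maps.
For these facts see \cite[\S 3]{HH}.

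A \emph{rational resolution} of a normal variety $Y$ is a proper birational map $\nu \colon X \to Y$ with $X$ smooth and $R^i\nu_* \OO_X = R^i \nu_* \omega_X = 0$ for all $i>0$.

\subsection{Actions of the multiplicative group}
Suppose that $\Gm$ acts on $X$.
An element $\eta$ of $H^i(X, \OO_X)$ or $H^i(X, \omega_X)$ has \emph{degree} $j$ if $t^*\eta = t^j \eta$ for all $t \in \Gm$; homogeneous components are denoted by a subscript.
The operator $\Car$ maps degree $j$ to degree $j/p$, and kills it if $p \nmid j$.

The first lemma is a weight estimate along attracting sets, of the kind used in \cite{Teleman}.

\begin{Lemma} \label{lem_weights}
Let $\Gm$ act linearly on $\PP^r$ and with positive weights on a vector space $\vv$.
Let $Z \subset \PP^r \times \vv$ be a smooth equidimensional closed stable subvariety, with no component contained in $\PP^r \times \{0\}$.
Then, for all $i$, the space $H^i(Z, \OO_Z)$ lies in degrees $\geq 0$ and $H^i(Z, \omega_Z)$ lies in degrees $>0$.
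\end{Lemma}

\begin{proof}
Every point of $Z$ has a limit as $t \to 0$.
By \cite{BB}, the variety $Z$ is the disjoint union of the attracting sets $A^+$ of the components $A$ of $Z^{\Gm}$, and each $A^+$ is smooth and is an affine bundle over $A$.
The filtration of $\PP^r$ by its attracting sets allows us to order the $A^+$ so that each is closed in the complement of the previous ones.
By the exact sequences of local cohomology, it is enough to bound the degrees of $H^i_{A^+}(\LL)$ for $\LL = \OO_Z$ and $\LL = \omega_Z$.

Let $z \in A$.
Write $a^+$, resp.\ $-a^-$, for the sum of the positive, resp.\ negative, degrees occurring in $T_z^*Z$.
If $a^+$ were zero, the linear functions on $\vv$, which have positive degrees, would vanish in the completed local ring of $Z$ at $z$.
This is excluded by hypothesis, so $a^+>0$.

Let $\mathcal{E}$ be the normal bundle of $A^+$.
The only nonzero local cohomology sheaf of $\LL$ along $A^+$ has an exhaustive increasing filtration with quotients $\LL|_{A^+} \otimes \det \mathcal{E} \otimes (S^m \mathcal{E}^*)^*$, for $m \geq 0$.
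Now $\mathcal{E}|_A$ has positive degrees adding up to $a^-$, and the direct image of $\OO_{A^+}$ on $A$ is non-negatively graded.
Hence $H^i_{A^+}(\LL)$ lies in degrees at least $a^- + \deg \LL|_A$.
This bound is $a^- \geq 0$ for $\OO_Z$ and $a^+>0$ for $\omega_Z$.
\end{proof}

We need the following trace formula \cite{Fulton}.
If $Z$ is projective over $\F_q$ and $\phi$ is a $q$-linear endomorphism of a coherent sheaf $\mathcal{M}$ on $Z$, then
\begin{equation} \label{eq_fulton}
\sum_{z \in Z(\F_q)} \tr(\phi \mid \mathcal{M}(z)) = \sum_i (-1)^i \tr(\phi \mid H^i(Z, \mathcal{M})) \quad \mbox{in } \F_q.
\end{equation}

\begin{Lemma} \label{lem_trace}
Let $X$ be a vector bundle of positive rank over a smooth geometrically connected projective $\F_q$-variety, with $\Gm$ acting by dilations, and let $f \in \F_q[X]$.
For $j \geq 1$, let $\kappa_{i,j}$ be the endomorphism of $H^i(X, \omega_X)_j$ given by $\eta \mapsto (\Car^n(f\eta))_j$.
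Then $\kappa_{i,j} = 0$ for $j(q-1) > \deg f$, and
$$ \sum_{x \in X(\F_q)} f(x) = \sum_{j \geq 1} \sum_{i \geq 0} (-1)^{\dim X - i} \tr \kappa_{i,j}. $$
\end{Lemma}

\begin{proof}
Only the component of $f$ of degree $j(q-1)$ contributes to $\kappa_{i,j}$, whence the first assertion.
For the second we may take $f$ homogeneous.
If its degree is not a positive multiple of $q-1$, both sides vanish.
Assume that it is $j(q-1)$ with $j \geq 1$.

Let $X^\circ$ be the complement of the zero section and let $Z = X^\circ/\Gm$.
Then $f$ is a section of $\OO_Z(j(q-1))$, and we apply \eqref{eq_fulton} to $\phi(\sigma) = f \sigma^q$ on $\OO_Z(-j)$.
The trace at $z \in Z(\F_q)$ is the value of $f$ at any of the $q-1$ rational points of $X^\circ$ over $z$.
As $f$ vanishes on the zero section, the left side of \eqref{eq_fulton} is $-\sum_x f(x)$.

The local cohomology of $\omega_X$ along the zero section lies in degrees $\leq 0$.
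Together with Serre duality this gives
$$ H^i(X, \omega_X)_j = H^i(X^\circ, \omega_{X^\circ})_j = H^i(Z, \omega_Z(j)) = H^{\dim X - 1 - i}(Z, \OO_Z(-j))^*. $$
The middle identification is locally $t^j \frac{dt}{t} \wedge \eta \mapsto t^j \eta$, with $t$ a fibre coordinate, so it respects Cartier operators.
Since $\Car^n$ is Serre dual to the $q$-th power map, $\kappa_{i,j}$ is the transpose of $\phi$, and the formula follows.
\end{proof}

\subsection{Reductive groups} \label{ss_groups}
We call $G$ \emph{basic} if $p$ is good for $G$ and $G$ is a direct product of general linear groups and simply connected simple groups not of type $\sf A$.
We give such a group its split $\F_p$-structure and fix a split maximal torus $T$ in a Borel subgroup $B$.
We put $G' = [G,G]$ and write $\U \subset G'$ and $\N \subset \g$ for the unipotent variety and the nilpotent cone.
Basic groups have the following properties; see \cite[\S\S 2, 5]{JaNil} and \cite{Premet} for the first two, and \cite[\S 9.3]{BR} and \cite[\S 5]{Ambrosio} for the third.
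\begin{enumerate}[label=(G\arabic*)]
\item The algebra $\g$ has a nondegenerate invariant symmetric form $(\,,)$ defined over $\F_p$, and the scheme-theoretic stabilizers $G_x$ of elements $x \in \g$ are smooth.
There are finitely many nilpotent orbits. They have even dimension and are stable under dilations.
\item For each $e \in \N$ there is an \emph{associated cocharacter} $\tau$. If $\g = \bigoplus \g(i)$ and $P_\tau$ are the grading and the parabolic subgroup defined by $\tau$, then $e \in \g(2)$, $G_e \leq P_\tau$, and $P_\tau \cdot e$ is dense in $\g(\geq 2)$.
\item There is a log-like map $\lambda \colon G \to \g$ defined over $\F_p$. It is $G$-equivariant and restricts to an isomorphism $\U \to \N$ with $\lambda(1) = 0$.
\end{enumerate}
On a general linear factor one takes $\lambda(g) = g-1$.
On the other factors one composes the natural or the adjoint representation with the projection onto $\g$ that is orthogonal for the trace form.
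We write $\lambda^{-1} \colon \N \to \U$ for the inverse isomorphism.

\subsubsection{Steinberg modules}
Let $\rho$ be the half sum of the positive roots, and let $2\rho^\vee$ be the sum of the positive coroots.
The simple $G'$-module $\St_n$ of highest weight $(q-1)\rho$ remains simple over the $n$-th Frobenius kernel $G'_n$, see \cite[II.3]{JaRAG}.
Its restriction to $G'(\F_q)$ is the reduction modulo $p$ of the ordinary Steinberg representation, which is absolutely irreducible, is defined over $\Z$, and has character zero on non-semisimple elements \cite{Humphreys}.

Let $\Delta \in \F_p[G']$ be the product of the principal minors of the fundamental representations, so that $\Delta(u^- t u) = \rho(t)$ on the big cell.
Then
\begin{equation} \label{eq_delta}
\Delta(g)^{q-1} = \langle v_+^*, g v_+ \rangle \qquad (g \in G'),
\end{equation}
where $v_+ \in \St_n$ is a highest weight vector and $v_+^* \in \St_n^*$ is the lowest weight vector with $\langle v_+^*, v_+ \rangle = 1$.

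The Frobenius twist $M^{(n)}$ of a rational $G'$-module $M$ is $M$ with $a \in k$ acting as $a^{1/q}$.
Its weights are those of $M$ multiplied by $q$, and $G'_n$ acts trivially on it.

\begin{Lemma} \label{lem_st}
Let $E$ be a finite dimensional $G'$-module whose weights $\mu$ all satisfy $\langle \mu, 2\rho^\vee \rangle < q$.
Then the image of any homomorphism $\St_n^* \otimes \St_n \otimes E \to M^{(n)}$ consists of $G'$-invariants.
\end{Lemma}

\begin{proof}
Consider the corresponding homomorphism $\St_n \otimes E \to \St_n \otimes M^{(n)}$.
Since $\St_n$ is simple over $G'_n$, its image is $\St_n \otimes N^{(n)}$ for a submodule $N \subset M$, and the original map takes values in $N^{(n)}$.
If $\nu$ is a dominant weight of $N$, then $(q-1)\rho + q\nu$ is a weight of $\St_n \otimes E$.
Therefore $q \langle \nu, 2\rho^\vee \rangle < q$, which forces $\nu = 0$.
So all weights of $N$ vanish and $G'$ acts trivially on $N$.
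\end{proof}

\section{Collapsings and transversal slices} \label{s_slices}
In this section $G$ is basic and $\orb \subset \N$ is a nonzero orbit of dimension $2d$.
Its boundary $\partial \orb = \overline{\orb} \setminus \orb$ has codimension at least two.

\begin{Definition}
A \emph{collapsing for $\orb$} is a map $\pi \colon X = G \times^P V \to \g$, $g * v \mapsto \Ad(g) v$, where $P$ is a parabolic subgroup and $V \subset \g$ is a $P$-stable subspace, such that $\pi(X) = \overline{\orb}$ and $\dim X = 2d$.
\end{Definition}

Such an $X$ is a closed subvariety of $G/P \times \g$, and $\Gm$ acts on it by dilations.
The fibres of $\pi$ over $\orb$ are finite, so $\pi^{-1}(\orb)$ is a single orbit, and it is finite and \'etale over $\orb$ by (G1).
The $k[\g]$-modules $H^i(X, \OO_X)$ and $H^i(X, \omega_X)$ are finitely generated, and for $i>0$ they are supported on $\partial \orb$.

\begin{Example} \label{ex_coll}
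\begin{enumerate}
\item Choose $e \in \orb$ with an associated cocharacter $\tau$ which is a dominant cocharacter of $T$.
By (G2), $G \times^{P_\tau} \g(\geq 2)$ is a collapsing for $\orb$ and an isomorphism over $\orb$.
We call it the \emph{standard resolution}.
It is defined over $\F_p$, and hence so is $\orb$.
\item If $\mathfrak{u}_P$ is the Lie algebra of the unipotent radical of $P$, then $T^*(G/P) = G \times^P \mathfrak{u}_P$ is a collapsing for the Richardson orbit of $P$.
\end{enumerate}
\end{Example}

\subsection{Restriction to a slice}
Fix a collapsing $\pi \colon X \to \g$ for $\orb$ and a point $e \in \partial \orb$, with associated cocharacter $\tau$.
By (G1) and (G2), the space $[\g, e] = (\Lie G_e)^\perp$ contains $\g(>0)$.
It therefore has a graded complement $\vv \subset \g(\leq 0)$.
Put $S = e + \vv$ and $X_S = X \times_\g S$.
The cocharacter $t \mapsto (\tau(t)^{-1}, t^2)$ of $G \times \Gm$ acts on $S$ and on $X_S$.
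It fixes $e$ and has positive weights on $\vv$.
Degrees on $X_S$ always refer to this action.

For a finitely generated $(G \times \Gm)$-equivariant $k[\g]$-module $N$, we set $N_S = N \otimes_{k[\g]} k[S]$.

\begin{Lemma} \label{lem_slice}
The following statements hold.
\begin{enumerate}
\item The action map $\gamma \colon G \times S \to \g$ is smooth.
If $Z \subset \N$ is closed and $G$-stable and $G \cdot e$ is open in $Z$, then $Z \cap S = \{e\}$.
\item The variety $X_S$ is smooth. For all $i$, the space $H^i(X_S, \OO_{X_S})$ lies in degrees $\geq 0$ and $H^i(X_S, \omega_{X_S})$ lies in degrees $>0$.
\item The functor $N \mapsto N_S$ is exact. It takes $H^i(X, \OO_X)$ to $H^i(X_S, \OO_{X_S})$ and, up to a shift of degrees, $H^i(X, \omega_X)$ to $H^i(X_S, \omega_{X_S})$.
For an equivariant submodule $N \subset H^i(X, \omega_X)$ one has $\Car(N)_S = \Car(N_S)$.
\end{enumerate}
\end{Lemma}

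\begin{proof}
The map $\gamma$ is smooth at $(1,e)$ by the choice of $\vv$.
Its smooth locus is $G \times S'$ for an open $\Gm$-stable subset $S' \subset S$, and $S' = S$ because $\Gm$ contracts $S$ to $e$.
By transversality $e$ is an isolated point of the $\Gm$-stable set $Z \cap S$, so it is its only point. This proves (1).

The base change of $X$ along $\gamma$ is $G \times X_S$.
Hence $G \times X_S \to X$ is smooth, $X_S$ is smooth and equidimensional, and each of its components meets $\pi^{-1}(\orb)$.
Lemma \ref{lem_weights} applies to $X_S \subset G/P \times S$ and gives (2).

By equivariance $\gamma^* N \cong k[G] \otimes N_S$, so the first two assertions of (3) follow from flat base change.
For the last one, let $\beta \colon W' \to W$ be a smooth map of smooth affine varieties, let $Z$ be a smooth variety over $W$, and put $Z' = Z \times_W W'$.
A $k[W]$-submodule $N \subset H^i(Z, \omega_Z)$ defines the submodule $\beta^! N = \beta^*N \otimes \omega_{W'/W}$ of $H^i(Z', \omega_{Z'})$.
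We claim that $\Car(\beta^! N) = \beta^! \Car(N)$.
If $\beta$ is \'etale, this holds because $k[W']$ is generated over $k[W]$ by $p$-th powers.
If $\beta$ is a projection $\mathbb{A}^m \times W \to W$, it holds because $\Car(\alpha \wedge \eta) = \Car(\alpha) \wedge \Car(\eta)$ and $\Car$ is surjective on top forms on $\mathbb{A}^m$.
Any $\beta$ is locally a composite of these two kinds, so the claim follows.
Applying it to $\gamma$ and to the projection $G \times S \to S$ finishes the proof.
\end{proof}

\subsection{Nilpotence of the Cartier operator}

\begin{Proposition} \label{prop_nilp}
Let $N' \subset N \subset H^i(X, \omega_X)$ be $k[\g]$-submodules stable under $G \times \Gm$ and under $\Car$.
If $N/N'$ is supported on $\partial \orb$, then $\Car^n(N) \subset N'$ for large $n$.
In particular, $\Car$ is nilpotent on $H^i(X, \omega_X)$ for $i>0$.
\end{Proposition}

\begin{proof}
The supports of the modules $(\Car^n(N) + N')/N'$ form a descending chain of closed $G$-stable subsets of $\partial \orb$.
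After replacing $N$ by $\Car^n(N) + N'$ for a large $n$, we may assume that they are all equal to the same set $Z$.
Suppose that $Z \neq \varnothing$, and form the slice $S$ at a point $e$ whose orbit is open in $Z$.

By Lemma \ref{lem_slice}, the module $N_S/N'_S$ is supported at $e$, so it is finite dimensional, and it is a graded subquotient of $H^i(X_S, \omega_{X_S})$.
Its degrees therefore lie between $1$ and some integer $m$.
As $\Car$ divides degrees by $p$, we have $\Car^n(N)_S = \Car^n(N_S) \subset N'_S$ as soon as $p^n > m$.
Thus $e$ is not in the support of $(\Car^n(N) + N')/N'$, a contradiction.
\end{proof}

\section{Splitting through the log-like map} \label{s_split}
We keep the assumptions of section \ref{s_slices}.
By (G1), the formula $([a,x],[b,x]) \mapsto (x,[a,b])$ defines a nondegenerate alternating form on $T_x\orb = [\g, x]$.
Its Pfaffian is a nowhere vanishing $G$-invariant section $\theta$ of $\omega_\orb$, defined over $\F_p$ and of degree $d$ for dilations.
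Thus $H^0(\orb, \omega_\orb) = k[\orb]\theta$, and the $G'$-invariants of this module are $k\theta$.

We transport $\Delta$ to the nilpotent cone, setting $\delta = \Delta \circ \lambda^{-1} \in \F_p[\N]$.

\subsection{The splitting}

\begin{Theorem} \label{th_split}
On $\orb$ one has $\Car(\delta^{p-1} \theta) = \theta$.
Moreover, $\theta$ extends to a regular form on the standard resolution.
\end{Theorem}

\begin{proof}
For $\xi \in \St_n^*$ and $v \in \St_n$, let $f_{\xi, v} \in k[\N]$ be the function $x \mapsto \langle \xi, \lambda^{-1}(x) v \rangle$.
Let $E \subset k[\orb]\theta$ be a finite dimensional $G'$-submodule.
Since $\lambda$ and $\Car$ are equivariant, the map
$$ \St_n^* \otimes \St_n \otimes E \longrightarrow (k[\orb]\theta)^{(n)}, \qquad \xi \otimes v \otimes \eta \longmapsto \Car^n(f_{\xi,v}\, \eta) $$
is a homomorphism of $G'$-modules.
Lemma \ref{lem_st} and \eqref{eq_delta} give
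\begin{equation} \label{eq_reynolds}
\Car^n(\delta^{q-1} E) \subset k\theta \quad \mbox{for all large } n.
\end{equation}
For $E = k\theta$ this holds already for $n=1$.
Hence $\Car(\delta^{p-1}\theta) = c\theta$ for a scalar $c$, which lies in $\F_p$ because $\delta$ and $\theta$ are defined over $\F_p$.
By iteration, $\Car^n(\delta^{q-1}\theta) = c^n \theta$ for all $n$.

Let $\pi \colon X \to \g$ be the standard resolution, so that $H^0(X, \omega_X)$ is a graded submodule of $k[\orb]\theta$.
We determine $c$ by computing in two ways the sum
$$ \Sigma_n = \sum_{x \in X(\F_q)} \delta(\pi(x))^{q-1}. $$

We first work in the group.
The element $z = \sum_{x \in X(\F_q)} \lambda^{-1}(\pi(x))$ of the group ring $\Z[G'(\F_q)]$ is central.
If $\chi$ is the character of the ordinary Steinberg representation, then $z$ acts on this representation by the scalar $\chi(z)/\chi(1)$.
All summands of $z$ are unipotent, so only those equal to $1$ contribute, and these come from the zero section of $X$.
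By the Bruhat decomposition,
$$ \chi(z)/\chi(1) = \lvert (G/P_\tau)(\F_q) \rvert \equiv 1 \pmod p. $$
Therefore $z$ acts as the identity on $\St_n$, and \eqref{eq_delta} yields $\Sigma_n = \langle v_+^*, z v_+ \rangle = 1$.

We now work in the Lie algebra, applying Lemma \ref{lem_trace} to $f = \delta^{q-1} \circ \pi$.
Let $K$ be the largest degree of a homogeneous component of $\delta$.
Then $\kappa_{i,j} = 0$ for $j>K$, and $K$ does not depend on $n$.
Take $n$ so large that $\Car^n$ kills $H^i(X, \omega_X)$ for all $i>0$, as permitted by Proposition \ref{prop_nilp}, and that \eqref{eq_reynolds} holds for $E = \bigoplus_{1 \leq j \leq K} H^0(X, \omega_X)_j$.
Then $\kappa_{i,j} = 0$ unless $(i,j) = (0,d)$, and the image of $\kappa_{0,d}$ lies in $k\theta \cap H^0(X, \omega_X)$.
As $\dim X$ is even, we obtain
$$ \tr \kappa_{0,d} = \Sigma_n = 1. $$
It follows that $\theta \in H^0(X, \omega_X)$ and that $c^n = 1$.
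This holds for all large $n$, so $c=1$.
\end{proof}

The splitting can be improved to one that vanishes along the boundary.
Note that $k[\orb]$ is the integral closure of $k[\overline{\orb}]$, and that it equals $k[X]$ for the standard resolution $X$.
It is non-negatively graded, with $k[\orb]_0 = k$.

\begin{Proposition} \label{prop_h}
Let $I \subset k[\orb]$ be the ideal of the complement of $\orb$ in $\Spec k[\orb]$.
There are $h \in I$ and $n \geq 1$ such that, with $h_r = h^{1 + q + \dots + q^{r-1}}$,
\begin{equation} \label{eq_h}
\Car^{nr}(h_r \theta) = \theta \quad \mbox{for all } r \geq 1.
\end{equation}
\end{Proposition}

\begin{proof}
Let $X$ be the standard resolution and $N = H^0(X, \omega_X)$.
By Theorem \ref{th_split} we have $N = k[\orb]\theta$, and $\Car(N) = N$ because $\Car(b^p \delta^{p-1} \theta) = b\theta$.
Proposition \ref{prop_nilp}, applied to $N' = \sum_{n \geq 0} \Car^n(I\theta)$, shows that $N' = N$.
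The summands of $N'$ are graded and $N_d = k\theta$, so one of them contains $\theta$.
This gives $\Car^n(h\theta) = \theta$ with $h \in I$, and $n \geq 1$ as $I$ is a proper ideal.
Finally $\Car^n(h_r \theta) = h_{r-1}\theta$ for $r \geq 2$, whence \eqref{eq_h}.
\end{proof}

\subsection{Main results for nilpotent orbits}

\begin{Theorem} \label{th_freg}
Let $\widetilde{\orb} \to \orb$ be a connected finite \'etale cover, for instance the identity.
Then $k[\widetilde{\orb}]$ is strongly $F$-regular and Gorenstein.
\end{Theorem}

\begin{proof}
Let $Y$ be the normalization of $\overline{\orb}$ in the function field of $\widetilde{\orb}$.
The preimage of $\orb$ in $Y$ is $\widetilde{\orb}$ and its complement has codimension at least two.
So $k[Y] = k[\widetilde{\orb}]$, and the canonical module of $Y$ is freely generated by the pull-back of $\theta$.
Equation \eqref{eq_h} holds on $\widetilde{\orb}$, because $\Car$ commutes with \'etale pull-back.
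Hence $\varphi(b) = \Car^n(b\theta)/\theta$ is a map as in section \ref{ss_ag} with $\varphi(h) = 1$.
The locus $h \neq 0$ in $Y$ lies in $\widetilde{\orb}$ and is smooth, so $k[Y]$ is strongly $F$-regular.
Being Cohen--Macaulay with free canonical module, it is Gorenstein.
\end{proof}

The next proof compares degrees on a slice, in the manner of the rationality criterion for graded rings in \cite{Watanabe}.

\begin{Theorem} \label{th_rat}
Let $X$ be a collapsing for $\orb$ and put $\widetilde{\orb} = \pi^{-1}(\orb)$.
Then $k[X] = k[\widetilde{\orb}]$ and $\nu \colon X \to Y = \Spec k[X]$ is a rational resolution.
\end{Theorem}

\begin{proof}
By Stein factorization $Y$ is the normalization of $\overline{\orb}$ in $k(X)$.
So $k[X] = k[\widetilde{\orb}]$, the map $\nu$ is proper and birational, and $Y$ is Gorenstein by Theorem \ref{th_freg}.
The submodule $H^0(X, \omega_X) \subset k[Y]\theta$ is stable under $\Car$, and the inclusion becomes an equality when $h$ is inverted.
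It thus contains $h_r\theta$ for large $r$, and then $\theta$ by \eqref{eq_h}.
Hence $\nu_* \omega_X = \omega_Y$.

Let $Z \subset \partial \orb$ be the support of $\bigoplus_{i>0} H^i(X, \OO_X)$.
Suppose that $Z \neq \varnothing$, and form the slice $S$ at a point whose orbit is open in $Z$.
Put $Y_S = Y \times_\g S$ and $m = \dim X_S$.
Since $G \times Y_S$ is smooth over $Y$, the variety $Y_S$ is Cohen--Macaulay, and $\nu_* \OO_{X_S} = \OO_{Y_S}$ and $\nu_* \omega_{X_S} = \omega_{Y_S}$.
Let $\mathcal{K}$ be the cone of $\OO_{Y_S} \to R\nu_* \OO_{X_S}$.
Its cohomology groups are the $H^i(X_S, \OO_{X_S})$ with $i>0$, and they are finite dimensional by Lemma \ref{lem_slice}.
The functor $\mathbb{D} = R\mathcal{H}om(-, \omega_{Y_S}[m])$ and Grothendieck duality produce a triangle
$$ \mathbb{D}\mathcal{K} \longrightarrow R\nu_* \omega_{X_S}[m] \longrightarrow \omega_{Y_S}[m]. $$
Thus the cohomology groups of $\mathbb{D}\mathcal{K}$ are the $H^i(X_S, \omega_{X_S})$ with $i>0$.
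On modules of finite length $\mathbb{D}$ is the $k$-linear dual, so
$$ \bigoplus_{i>0} H^i(X_S, \OO_{X_S})^* \cong \bigoplus_{i>0} H^i(X_S, \omega_{X_S}), $$
and this isomorphism is $\Gm$-equivariant by naturality.
By Lemma \ref{lem_slice} (2) the left side lies in degrees $\leq 0$ and the right side in degrees $>0$.
Both vanish, contradicting the choice of $S$.

We conclude that $R\nu_* \OO_X = \OO_Y$.
Since $Y$ is Cohen--Macaulay, duality gives $R\nu_* \omega_X = \omega_Y$.
\end{proof}

\section{Passage to arbitrary classes} \label{s_reduction}
In this section $G$ is connected reductive, $[G,G]$ is simply connected and $p$ is good for $G$.

\begin{Theorem} \label{th_main}
Let $\orb$ be a conjugacy class in $G$ or an adjoint orbit in $\g$.
The normalization of $\overline{\orb}$ is strongly $F$-regular and Gorenstein, and it has a $G$-equivariant rational resolution.
\end{Theorem}

\begin{proof}
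Let $\orb$ be the class of an element with Jordan decomposition $su$, and put $M = G_s$.
This group is connected and reductive \cite{Steinberg}, and $p$ is good for it.
Choose a maximal torus $T \leq M$, and let $Q_M^\vee \subset Q^\vee \subset X_*(T)$ be the coroot lattices of $M$ and $G$.
The quotient $X_*(T)/Q^\vee$ is torsion free, and $Q^\vee/Q_M^\vee$ has no $p$-torsion because $p$ is good \cite{Steinberg}.
So the simply connected cover of $[M,M]$ is \'etale.
It is the derived subgroup of a basic group $H$.

It follows that $M$ and $H$ have the same unipotent variety and the same nilpotent cone, equivariantly for their common adjoint group.
Through the log-like map of $H$, the $M$-class $\orb_M$ of $u$ is isomorphic to a nilpotent orbit of $H$.
By Theorems \ref{th_freg} and \ref{th_rat}, the variety $Y_M = \Spec k[\orb_M]$ is strongly $F$-regular and Gorenstein, and it has an $M$-equivariant rational resolution $X_M$.
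(If $u=1$, both are a point.)

The map $G \times^M M \to G$, $g * x \mapsto gxg^{-1}$, is \'etale at $1 * su$, since $\Ad(su) - 1$ is invertible on $\g/\m$; this is the \'etale slice of \cite[\S 4]{Ambrosio}.
Its restriction $G \times^M s\orb_M \to \orb$ is bijective by uniqueness of the Jordan decomposition, and has injective differentials.
It is therefore an isomorphism.
Thus $\orb$ is open in the normal affine variety $Y = G \times^M Y_M$, with complement of codimension at least two.
The boundary of $\orb$ in $G$ also has codimension at least two, because $\overline{\orb}$ is a finite union of classes of even dimension.
Hence $Y = \Spec k[\orb]$ is the normalization of $\overline{\orb}$.

The product $G \times Y_M$ is Gorenstein.
It is strongly $F$-regular by the criterion of section \ref{ss_ag}, as the smooth affine variety $G$ is Frobenius split.
Both properties descend along the smooth surjection $G \times Y_M \to Y$.
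Flat base change along the same map shows that $G \times^M X_M \to Y$ is a rational resolution.

For the orbit of $x = x_s + x_n \in \g$ we take $M = G_{x_s}$, which is connected because $p$ is not a torsion prime for $G$ \cite{Steinberg}.
The map $G \times^M \m \to \g$ is \'etale at $1 * x$, and the same argument applies.
\end{proof}

\section{Applications and examples} \label{s_appl}

\subsection{Cotangent bundles of partial flag varieties}
A line bundle on $G/P$ is globally generated if and only if its weight is dominant.
We use the same symbol for its pull-back to $T^*(G/P)$, and we write $\mathcal{T}$ for the tangent sheaf of $G/P$.

\begin{Theorem} \label{th_cotangent}
Let $G$ be connected reductive with $p$ good, let $P \leq G$ be a parabolic subgroup and let $\LL$ be a globally generated line bundle on $G/P$.
Then $H^i(T^*(G/P), \LL) = 0$ for all $i>0$.
Equivalently, $H^i(G/P, S^m \mathcal{T} \otimes \LL) = 0$ for all $i>0$ and $m \geq 0$.
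\end{Theorem}

\begin{proof}
The variety $G/P$ depends only on the adjoint group, so we may assume that $G$ is basic and that $P \neq G$.
Let $X = T^*(G/P)$ be the collapsing of Example \ref{ex_coll} (2), and let $h$ and $n$ be given by Proposition \ref{prop_h} for the Richardson orbit $\orb$.
As a cotangent bundle, $X$ carries a nowhere vanishing $G$-invariant top form.
On the open orbit it is proportional to $\theta$, so $\theta$ trivializes $\omega_X$.
By \eqref{eq_h}, the rule $b \mapsto \Car^{nr}(b\theta)/\theta$ defines a map $F^{nr}_* \OO_X \to \OO_X$ sending $h_r$ to $1$.
Tensoring with $\LL$, we see that the identity of $H^i(X, \LL)$ factors as
\begin{equation} \label{eq_factor}
H^i(X, \LL) \longrightarrow H^i(X, \LL^{q^r}) \xrightarrow{\ h_r\ } H^i(X, \LL^{q^r}) \longrightarrow H^i(X, \LL).
\end{equation}

The total space $L$ of $\LL^{-1}$ over $X$ is closed in $G/P \times \g \times H^0(G/P, \LL)^*$.
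Hence $H^i(L, \OO_L) = \bigoplus_{m \geq 0} H^i(X, \LL^m)$ is a finitely generated $k[L]$-module.
The locus $h \neq 0$ in $X$ is finite over $\Spec k[\orb][1/h]$, so it is affine.
For $i>0$ it follows that a single power of $h$ kills $H^i(X, \LL^m)$ for all $m \geq 0$.
For large $r$ the middle map in \eqref{eq_factor} is then zero, and so is $H^i(X, \LL)$.
\end{proof}

\subsection{Good filtrations and comparison with characteristic zero}
Let $G$ be basic.
A Frobenius splitting of a $G'$-variety is \emph{$B$-canonical} if it is $T$-invariant and is killed by the divided powers $e_\alpha^{(m)}$ for all simple roots $\alpha$ and all $m \geq p$.
By a theorem of Mathieu \cite{Mathieu}, see \cite[Theorem 4.2.13]{BK}, the ring of functions on a $G'$-variety with such a splitting has a good filtration.

The dominant associated cocharacters in (G2) are the same as in characteristic zero \cite{Premet}.
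We write $\orb_\C$ for the complex nilpotent orbit with the same cocharacter as $\orb$.
The graded character of $\C[\orb_\C]$ is known, see \cite{McGovern}.

\begin{Theorem} \label{th_good}
Let $G$ be basic and let $\orb = G \cdot e$ be a nilpotent orbit.
\begin{enumerate}
\item For $G_e^\circ \leq H \leq G_e$, the $G'$-module $k[G/H]$ has a good filtration. In particular, so does $k[\orb]$.
\item For every $m$, the modules $k[\orb]_m$ and $\C[\orb_\C]_m$ have the same character.
\item If $\overline{\orb}$ is normal, then $\overline{\orb_\C}$ is normal.
\end{enumerate}
\end{Theorem}

\begin{proof}
We may assume $e \neq 0$.
By Theorem \ref{th_split}, the map $b \mapsto \Car(b\delta^{p-1}\theta)/\theta$ splits the \'etale cover $G/H$ of $\orb$.
By \eqref{eq_delta}, it is the image of $v_+^* \otimes v_+$ under a $G'$-homomorphism from $\St_1^* \otimes \St_1$ to $\operatorname{Hom}(F_* \OO_{G/H}, \OO_{G/H})$.
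This vector has weight zero, and $e_\alpha^{(m)}(v_+^* \otimes v_+) = (e_\alpha^{(m)} v_+^*) \otimes v_+ = 0$ for $m \geq p$.
So the splitting is $B$-canonical, and (1) follows.

The standard resolution $X$ has an obvious smooth model $\mathcal{X}$ over $\Z_{(p)}$, which is a vector bundle over a flag scheme and whose complex fibre resolves $\overline{\orb_\C}$.
By Theorem \ref{th_rat}, $H^i(X, \OO_X) = 0$ for $i>0$.
Cohomology and base change on the flag scheme shows that each $H^0(\mathcal{X}, \OO_{\mathcal{X}})_m$ is a free $\Z_{(p)}$-module of finite rank which specializes to $k[\orb]_m$ and to $\C[\orb_\C]_m$.
This gives (2).

Finally, $\overline{\orb}$ is normal if and only if $k[\g]_m \to k[\orb]_m$ is surjective for all $m$.
By Nakayama's lemma surjectivity then holds over $\Z_{(p)}$, and hence over $\C$.
\end{proof}

\subsection{Symplectic transvections}
The following class is not Richardson, so its splitting does not come from a cotangent bundle.
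Theorem \ref{th_split} can nevertheless be checked on it by hand.

\begin{Example}
Let $G = \Sp_{2r}(k)$ with $r \geq 2$ and $p \neq 2$.
The class of transvections has the \'etale double cover $k^{2r} \setminus \{0\}$, where $v$ is sent to $1 + \langle -, v \rangle v$.
Write $v = (x_1, \dots, x_r, y_r, \dots, y_1)$ in a symplectic basis and put $z_j = x_j y_j$.
The form $\theta$ pulls back to a multiple of $dx \wedge dy$, and $\Delta$ pulls back to
$$ (1+z_1)(1+z_1+z_2) \cdots (1+z_1+\dots+z_r). $$
The $(p-1)$-st power of this polynomial has degree $r(p-1)$ in the $z_j$.
Its only monomial with all exponents congruent to $-1$ modulo $p$ is therefore $(z_1 \cdots z_r)^{p-1}$, which has coefficient $1$.
Hence $\Car(\Delta^{p-1} dx \wedge dy) = dx \wedge dy$.
\end{Example}

Two questions remain open here.
We have not proved the converse of Theorem \ref{th_good} (3), which would make the list of normal orbit closures independent of the good prime $p$.
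Also, the function $\Delta$ makes sense in bad characteristic, where our proof does not apply for lack of a log-like map, and we do not know whether it splits all unipotent classes in that case.

\end{document}
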